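\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{question}[thm]{Question}
\theoremstyle{remark}
\newtheorem{ex}[thm]{Example}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\N}{\mathbb N}
\newcommand{\E}{\mathbb E}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cG}{\mathcal G}
\newcommand{\cL}{\mathcal L}
\newcommand{\cT}{\mathcal T}
\newcommand{\fA}{\mathfrak A}
\newcommand{\cat}{{\rm CAT(0)}}
\DeclareMathOperator{\Av}{Av}
\DeclareMathOperator{\Prob}{Prob}

\begin{document}

\title{Commensurating HNN-extensions: CAT(0) groups that are not automatic}
\author{Claude}
\date{Autonomous unpublished manuscript}

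\begin{abstract}
We prove that a generalized Baumslag--Solitar group of any rank is automatic if and only if its modular homomorphism has finite image, and that it is asynchronously automatic if and only if this image is virtually diagonalizable over $\Q$. This answers a question of Leary and Minasyan. It follows that there are \cat{} groups that are not automatic, even asynchronously, and that automaticity is not a quasi-isometry invariant.
\end{abstract}

\maketitle

\section{Introduction}

Many groups of non-positive curvature carry automatic structures in the sense of Epstein et al.\ \cite{Eps}. Hyperbolic groups do, and so do groups acting geometrically on \cat{} cube complexes \cite{NR}. It has long been asked whether every \cat{} group is automatic, and whether every \cat{} group has the stronger property of being biautomatic; see \cite[Open Question~2]{Elder} and \cite[Question~13]{McC}. Leary and Minasyan \cite{LM} answered the second question in the negative. In this paper we answer the first.

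The groups studied in \cite{LM} are the HNN-extensions
\[G(A,L')=\langle \Z^n,t \,\|\, tct^{-1}=Ac \text{ for all } c\in L'\rangle,\]
where $A\in GL(n,\Q)$ and $L'$ has finite index in $\Z^n\cap A^{-1}\Z^n$. By \cite[Theorem~1.1]{LM}, such a group is \cat{} precisely when $A$ is conjugate in $GL(n,\R)$ to an orthogonal matrix, and it is biautomatic precisely when $A$ has finite order. The example to keep in mind is
\[G_P=\langle a,b,t \,\|\, [a,b]=1,\ ta^2b^{-1}t^{-1}=a^2b,\ tab^2t^{-1}=a^{-1}b^2\rangle,\]
for which $A$ is the rotation through $\arccos(3/5)$.

Valiunas \cite{Val} later proved that if $A$ has infinite order then $G(A,L')$ does not embed in a biautomatic group. Shepherd and Valiunas \cite{SV} extended these results to the \emph{rank $n$ generalized Baumslag--Solitar groups} (\emph{GBS groups}), that is, to fundamental groups of finite graphs of groups with all vertex and edge groups isomorphic to $\Z^n$. Hughes and Valiunas \cite{HV} found further \cat{} groups that are not biautomatic. All of these obstructions use the two-sided fellow traveller property. They leave open whether $G(A,L')$ can be automatic when $A$ has infinite order, which is \cite[Question~12.1]{LM}. We show that it cannot, and we also decide when it has the much weaker property of being asynchronously automatic.

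\begin{thm}\label{thm:LM}
Let $G=G(A,L')$. Then
\begin{enumerate}
\item $G$ is automatic $\Leftrightarrow$ $A$ has finite order;
\item $G$ is asynchronously automatic $\Leftrightarrow$ some positive power of $A$ is diagonalizable over $\Q$.
\end{enumerate}
\end{thm}

\begin{cor}\label{cor:cat}
The \cat{} group $G_P$ is neither automatic nor asynchronously automatic. Neither property is invariant under quasi-isometry, even among groups acting geometrically on one and the same \cat{} space.
\end{cor}

As far as we know, no \cat{} group was previously known to be non-automatic. Theorem~\ref{thm:LM} is a special case of our main result, in which the cyclic group $\langle A\rangle$ is replaced by the image of the modular homomorphism.

\begin{thm}\label{thm:main}
Let $G$ be a rank $n$ GBS group with modular homomorphism $\Delta:G\to GL(n,\Q)$. Then
\begin{enumerate}
\item $G$ is automatic $\Leftrightarrow$ $G$ is biautomatic $\Leftrightarrow$ $\Delta(G)$ is finite;
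\item $G$ is asynchronously automatic $\Leftrightarrow$ some finite-index subgroup of $\Delta(G)$ is conjugate in $GL(n,\Q)$ to a group of diagonal matrices.
\end{enumerate}
\end{thm}

The second equivalence in (1) is \cite[Theorem~1.1]{SV}. The existence of the structures in (2) is a routine extension of the case of Baumslag--Solitar groups \cite[Section~7.4]{Eps}. What is new is the necessity of the two conditions for automaticity and asynchronous automaticity. Among the groups $\Z^2\rtimes\Z$, statement (2) recovers the facts that the Heisenberg group \cite[Section~8.2]{Eps} and lattices in Sol \cite{Brady} are not asynchronously automatic.

Here is the idea of the proof for $G_P$. We first show that, on suitable large balls in the group, the final parts of the normal forms run efficiently through the Bass--Serre tree. Fix a non-trivial $c\in\Z^2$, and compare the normal forms of $y$ and $yc$ as they cross successive edges of the tree. At each crossing they differ by an element of $\Z^2$ of bounded length, which one may think of as a carry. After averaging over $y$, the carries at consecutive edges differ exactly by the rotation $A$. On the other hand, cutting and pasting in the automaton shows that the carries are read off a uniformly random path in a finite graph. By Perron--Frobenius theory their averages are then nearly periodic, which is impossible for a rotation of infinite order.

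Directions of cycles in an automaton were used to study abelian groups by Neumann and Shapiro \cite{NS} and by Bridson \cite{Bri}, and they underlie the boundary argument of \cite{LM}. We use them in Section~\ref{sec:cycles}. Our averaging argument takes the place of the action of the commensurator on the boundary, which is not available for a one-sided structure.

Section~\ref{sec:background} fixes notation. Section~\ref{sec:cycles} describes the cycles of the automaton that represent elliptic elements, and Section~\ref{sec:generic} finds large balls on which normal forms are well behaved. The averaging argument is in Section~\ref{sec:average}. Theorem~\ref{thm:main} is proved in Section~\ref{sec:proof}. Section~\ref{sec:examples} gives examples, and Section~\ref{sec:open} lists some questions that remain open.

\section{Background and notation}\label{sec:background}

\subsection{The modular homomorphism}
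In Sections~\ref{sec:background}--\ref{sec:proof}, $G$ is a rank $n$ GBS group, $n\ge1$, and $T$ is its Bass--Serre tree, with metric $d_T$. The tree is locally finite and all vertex and edge stabilizers are commensurable. An element is \emph{elliptic} if it fixes a vertex, and \emph{hyperbolic} otherwise. We fix a vertex $o$ with stabilizer $H\cong\Z^n$, put $V=H\otimes\Q$, and fix a norm on $V\otimes\R$.

An elliptic element $x$ has a power $x^m\in H$ with $m>0$, and we write $[x]=x^m\otimes\frac1m\in V$. The map $x\mapsto[x]$ identifies each vertex or edge stabilizer with a lattice in $V$. If $[x]$ and $[x']$ span the same line, then $x$ and $x'$ have a common non-trivial power.

The \emph{modular homomorphism} $\Delta:G\to GL(V)$ is defined by $\Delta(g)[x]=[gxg^{-1}]$. It is trivial on elliptic elements. It is the linear part of an affine action of $G$ on $V$, in which each elliptic $x$ translates by $[x]$ and the stable letters act linearly \cite[Lemma~2.1]{SV}. Writing $\pi(g)$ for the image of $0$ under $g$, we have
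\begin{equation}\label{eq:cocycle}
\pi(gh)=\pi(g)+\Delta(g)\pi(h),\qquad \pi(x)=[x]\ \text{ for elliptic } x.
\end{equation}

\subsection{Automatic structures}
Let $\cA$ be a finite generating alphabet for $G$, closed under inversion. We write $d$ for the word metric, $|g|=d(1,g)$, and $B(r)=\{g: |g|\le r\}$. A path $\gamma$ in the Cayley graph is a sequence of \emph{points} $\gamma(0),\dots,\gamma(m)\in G$. The \emph{position} of a point $p$ is the vertex $po\in T$. Put $\rho=\max_{a\in\cA}d_T(o,ao)$, so that $d_T(po,p'o)\le\rho\, d(p,p')$.

Paths $\gamma,\gamma'$ of lengths $m,m'$ \emph{asynchronously $K$-fellow travel} if there is a sequence of pairs $(s,s')$ leading from $(0,0)$ to $(m,m')$, in which each step raises each coordinate by $0$ or $1$, such that $d(\gamma(s),\gamma'(s'))\le K$ for all pairs in the sequence. We call these pairs of times, and the corresponding points, \emph{matched}.

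We use the following standard characterization \cite[Theorems~7.2.4, 7.2.8 and 7.3.2]{Eps}; see also \cite{Sha}. The group $G$ is \emph{asynchronously automatic} if and only if there are a regular language $\cL\subseteq\cA^*$ mapping bijectively onto $G$ and a constant $K$ with this property: if $\gamma_g$ is the path from $1$ to $g$ labelled by a word of $\cL$, then $\gamma_g$ and $\gamma_{g'}$ asynchronously $K$-fellow travel whenever $d(g,g')\le1$. In general $\gamma_g$ and $\gamma_{g'}$ then asynchronously $Kd(g,g')$-fellow travel. If $G$ is automatic, then there is such a language for which, in addition,
\begin{equation}\label{eq:length}
\text{the length of }\gamma_g\text{ is at most } K(|g|+1)\quad\text{for all } g\in G
\end{equation}
\cite[Theorem~2.5.1 and Lemma~2.3.9]{Eps}. This is the only further property of automatic groups that we need.

Let $\fA$ be a deterministic automaton accepting $\cL$, in which every state lies on an accepted path. Its edges will be called \emph{transitions}. We regard $\gamma_g$ as a path both in the Cayley graph and in $\fA$, so each of its points has a state and a position. For a path $\sigma$ in $\fA$ we write $\overline\sigma$ for the element of $G$ that it represents. Since $\cL$ maps injectively to $G$, we have:
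\begin{itemize}
\item[(U)] two paths in $\fA$ with the same initial state and the same terminal state are equal if they represent the same element.
\end{itemize}

\subsection{Random paths in a finite graph}
We need one consequence of Perron--Frobenius theory.

\begin{lemma}\label{lem:PF}
Let $\Gamma$ be a finite directed graph. There is $\nu\ge1$ such that for every $\varepsilon>0$ the following holds for all large $N$. Let $v_0,\dots,v_N$ be the vertices of a random path of length $N$ in $\Gamma$, and suppose that any two paths with the same initial vertex and the same terminal vertex are equally likely. Then
\[\sum_{k=0}^{N-\nu}\sum_{v}\bigl|\Prob(v_{k+\nu}=v)-\Prob(v_k=v)\bigr|\le\varepsilon N .\]
\end{lemma}

\begin{proof}
Let $\nu$ be a common multiple of the periods of those strongly connected components that contain a cycle, and let $|\Gamma|$ be the number of vertices. The left side is a convex function of the distribution. So we may condition on the endpoints, on the times at which the path changes component, and on the edges used at those times. The path then consists of at most $|\Gamma|$ pieces, each uniformly distributed among the paths of some length $l$ from some $u$ to some $u'$ within one component.

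Let $M$ be the adjacency matrix of that component and $\lambda$ its spectral radius. The piece is at $v$ after $k$ steps with probability
\[(M^k)_{uv}(M^{l-k})_{vu'}/(M^l)_{uu'}.\]
By the Perron--Frobenius theorem \cite[Chapter~1]{Sen}, $\lambda^{-k}M^k$ converges as $k\to\infty$ in each residue class modulo $\nu$. An entry of the limit is positive unless that entry of $M^k$ vanishes throughout the class. Hence, given $\kappa>0$, the probability above is within $\kappa$ of a $\nu$-periodic function of $k$, provided $k$ and $l-k$ exceed a constant depending only on $\Gamma$ and $\kappa$. The sum in the statement is therefore at most $2\kappa|\Gamma|N$ plus a constant depending only on $\Gamma$ and $\kappa$.
\end{proof}

\section{Elliptic cycles in the automaton}\label{sec:cycles}

In Sections~\ref{sec:cycles}--\ref{sec:average} we assume that $G$ is asynchronously automatic, and we fix $\cL$, $K$ and $\fA$ as above. A \emph{loop} is a non-empty closed path in $\fA$. A state is \emph{flat} if some loop based at it represents an elliptic element.

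\begin{lemma}\label{lem:cycle}
The strongly connected component of a flat state is a simple cycle. Read from any of its states, this cycle represents a non-trivial elliptic element.
\end{lemma}

\begin{proof}
Let $\beta$ be a loop at $q$ with $\overline\beta$ elliptic, and let $\sigma$ be any loop at $q$. Choose $M>0$ so that $x_j=\overline\sigma^{\,j}\overline\beta^{M}\overline\sigma^{\,-j}$ lies in $H$ for $j=0,\dots,n$. For non-negative integers $k_0,\dots,k_n$, the path
\[\beta^{Mk_0}\sigma\beta^{Mk_1}\sigma\cdots\sigma\beta^{Mk_n}\]
represents $x_0^{k_0}\cdots x_n^{k_n}\overline\sigma^{\,n}$. As $H$ has rank $n$, two different tuples give the same element, and so the same path by (U). Two words satisfying a non-trivial relation in a free monoid are powers of a common word \cite[Chapter~1]{Lot}. Thus this is true of the labels of $\beta$ and $\sigma$.

It follows that every path from $q$ within its component is labelled by a prefix of the label of $\beta\beta\beta\cdots$. Since $\fA$ is deterministic, each state of the component has just one outgoing transition within the component, which is therefore a simple cycle. The loop $\beta$ is a power of this cycle, so the cycle represents an elliptic element, and this element is non-trivial by (U). Changing the base state conjugates it.
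\end{proof}

We call these cycles, and the transitions on them, \emph{flat}. For a flat state $q$, let $b_q$ be the element represented by the flat cycle based at $q$.

\begin{defn}
A \emph{run} of $\gamma_g$ is a maximal subpath, possibly of length $0$, that lies in a flat cycle. Its \emph{direction} is the line in $V$ spanned by $\Delta(p)[b_q]$, where $p$ is a point of the run and $q$ is the state at that point. The \emph{$r$-tail} of $\gamma_g$ is the longest terminal subpath containing at most $r$ non-flat transitions.
\end{defn}

The direction does not depend on the point chosen. A path has at most one run in each flat cycle, and the $r$-tail contains every run that it meets.

\begin{lemma}\label{lem:basic}
The following hold, with bounds independent of $g\in G$.
\begin{enumerate}
\item Distinct runs of $\gamma_g$ have distinct directions.
\item In $\gamma_g$, a given non-flat state occurs at most once at any given position. A given non-flat transition starts at most once from any given position.
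\item If the positions of a subpath of $\gamma_g$ lie in a ball of radius $r$, then its number of non-flat transitions is bounded in terms of $r$. Conversely, the positions of a subpath with at most $r$ non-flat transitions form a set of diameter bounded in terms of $r$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Let $p,p'$ be points of two different runs, in this order, with states $q,q'$. Put $x=pb_qp^{-1}$ and $x'=p'b_{q'}p'^{-1}$. Inserting $i$ copies of the flat cycle at $p$ and $j$ copies at $p'$ gives an accepted path representing $x^ix'^jg$. Different pairs $(i,j)$ give different paths. If the directions were equal, we would have $x^i=x'^{\pm j}$ for some $i,j>0$. Then either $(i,0)$ and $(0,j)$, or $(i,j)$ and $(0,0)$, would give the same element, contrary to (U).

(2) A subpath between two occurrences of the same state at the same position is a loop representing an element of $H$. By Lemma~\ref{lem:cycle} all its states and transitions are flat.

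(3) The first statement follows from (2) and the local finiteness of $T$. The second holds because each $b_q$ is elliptic, so that the positions of a run have uniformly bounded diameter.
\end{proof}

Finally, let $W\leqslant V$ be the span of those lines $\Delta(g)\,\Q[b_q]$, with $g\in G$ and $q$ flat, whose $\Delta(G)$-orbit is finite. Thus $W$ is spanned by a finite $\Delta(G)$-invariant set of lines.

\section{Generic normal forms}\label{sec:generic}

A path in $\fA$ is \emph{plain} if none of its states is flat. A plain path $\sigma$ from $q$ to $q'$ is \emph{redundant} if there are infinitely many plain paths $\sigma'$ from $q$ to $q'$ with $\overline{\sigma'}o=\overline\sigma o$. As $T$ is locally finite,
\begin{equation}\label{eq:proper}
\text{the length of a non-redundant plain path $\sigma$ is bounded in terms of } d_T(o,\overline\sigma o).
\end{equation}

\begin{defn}
An element $g\in G$ is \emph{$R$-generic} if every run in the $R$-tail of $\gamma_g$ has length greater than $R$, and no subpath of the $R$-tail is a redundant plain path. We write $\cG_R$ for the set of $R$-generic elements. A subset of $G$ is \emph{thick} if it contains balls $gB(r)$ of every radius $r$.
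\end{defn}

The sets $\cG_R$ decrease as $R$ increases.

\begin{lemma}\label{lem:thick}
Each set $\cG_R$ is thick.
\end{lemma}

\begin{proof}
Call $E\subseteq G$ \emph{sparse} if there are an infinite subset $\Sigma$ of a vertex stabilizer and a number $m$ such that no element lies in more than $m$ of the translates $xE$, $x\in\Sigma$. Replacing $\Sigma$ by $x_0^{-1}\Sigma\cap H$ for a suitable $x_0\in\Sigma$, we may assume that $\Sigma\subseteq H$. Let $\mu$ be a translation-invariant finitely additive probability measure on the abelian group $H$. If $E$ is sparse and $h\in G$, then $\{c\in H: ch\in E\}$ has infinitely many translates with multiplicity at most $m$, so it is $\mu$-null.

We exhibit two kinds of sparse set. Fix a vertex $w\in Go$. Note that for $c\in H$ the element $pcp^{-1}$ is the same for all $p$ with $po=w$, because $H$ is abelian.

First, fix a flat state $q$ and an integer $l\ge0$. Let $E$ be the set of $g$ such that $\gamma_g$ has a run of length $l$ starting at state $q$ and position $w$. Choose $M>0$ with $b_q^M\in H$, and put $x=pb_q^Mp^{-1}$, where $po=w$. For $g\in E$ and $j\ge0$, the path $\gamma_{x^jg}$ is obtained from $\gamma_g$ by inserting $jM$ copies of the flat cycle into this run. The length of the new run determines $j$. So the sets $x^jE$ are disjoint and $E$ is sparse.

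Second, for a plain path $\sigma$, let $E(\sigma)$ be the set of $g$ such that $\gamma_g$ contains $\sigma$ as a subpath ending at position $w$. Suppose $\sigma$ is redundant, and let $\sigma_1,\sigma_2,\dots$ be distinct plain paths with the same end states as $\sigma$ and with $\overline{\sigma_j}=\overline\sigma c_j$, $c_j\in H$. The $c_j$ are distinct by (U). Put $x_j=pc_jp^{-1}$, where $po=w$. Substituting $\sigma_j$ for $\sigma$ shows that $x_jE(\sigma)\subseteq E(\sigma_j)$. An occurrence of any $\sigma_j$ ending at $w$ has both ends at non-flat states, at positions within $d_T(o,\overline\sigma o)$ of $w$. By Lemma~\ref{lem:basic}(2), an element lies in boundedly many of the sets $E(\sigma_j)$. So $E(\sigma)$ is sparse.

Now fix $r$. For $c\in H$ and $h\in B(r)$, the positions of the $R$-tail of $\gamma_{ch}$ lie in a ball about $o$ whose radius depends only on $R$ and $r$. Also, plain subpaths of the $R$-tail have length at most $R$. So there are finitely many sparse sets whose union contains every element $ch$ that is not $R$-generic. Hence $cB(r)\subseteq\cG_R$ for all $c\in H$ outside a $\mu$-null set.
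\end{proof}

Long runs can be seen from nearby normal forms. The proof is the familiar pigeonhole argument on word differences; compare \cite[Lemma~5.2]{LM}.

\begin{lemma}\label{lem:match}
For each $r\ge1$ there is $r^+\ge r$ with the following property. If $g$ is $r^+$-generic and $d(g,g')\le r$, then the direction of each run in the $r$-tail of $\gamma_g$ is the direction of a run in the $r^+$-tail of $\gamma_{g'}$.
\end{lemma}

\begin{proof}
The $r$-tail of $\gamma_g$ is matched with a terminal subpath of $\gamma_{g'}$. By Lemma~\ref{lem:basic}(3), that subpath lies in the $r^+$-tail if $r^+$ is large enough in terms of $r$.

Consider a run in the $r$-tail of $\gamma_g$, starting at a point $p$ with state $q$. It has length greater than $r^+$. Its points $pb_q^j$ are matched with points $pb_q^ju_j$ of $\gamma_{g'}$, where $|u_j|\le Kr$. If $r^+$ is large enough, there are $j<j'$ such that $u_j=u_{j'}=u$ and the two matched points have the same state. The subpath of $\gamma_{g'}$ between them is a loop representing the elliptic element $u^{-1}b_q^{j'-j}u$. It therefore lies in a run, whose direction is spanned by
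\[\Delta(pb_q^ju)[u^{-1}b_q^{j'-j}u]=(j'-j)\Delta(p)[b_q].\qedhere\]
\end{proof}

\begin{prop}\label{prop:tame}
There is a constant $D$ such that for every $R\ge D$ the following set is thick:
\[\cT_R=\left\{g\in\cG_R\;\middle|\;
\begin{array}{l}\text{every run in the $R$-tail of $\gamma_g$ lies in the $D$-tail}\\ \text{and has direction contained in $W$}\end{array}\right\}.\]
\end{prop}

\begin{proof}
Let $\cG_R^j$ be the set of $g\in\cG_R$ such that the $R$-tail of $\gamma_g$ has at most $j$ runs. These sets decrease with $R$, and $\cG_R^j=\cG_R$ when $j$ is the number of flat cycles. So there is a least $J\ge0$ such that $\cG_R^J$ is thick for all $R$. We claim that there are $R_0$ and $D$ such that
\begin{equation}\label{eq:late}
\begin{array}{c}\text{if $R\ge D$ and $gB(R_0)\subseteq\cG_R^J$,}\\ \text{then every run in the $R$-tail of $\gamma_g$ lies in the $D$-tail.}\end{array}
\end{equation}
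If $J=0$ we may take $R_0=D=1$. Otherwise choose $R_0\ge1$ so that $\cG_{R_0}^{J-1}$ contains no ball of radius $R_0$, and put $D=R_0^+$. Under the hypothesis of \eqref{eq:late}, some $g_1\in gB(R_0)$ has at least $J$ runs in the $R_0$-tail of $\gamma_{g_1}$. Their directions are distinct by Lemma~\ref{lem:basic}(1), and $g_1$ is $D$-generic. By Lemma~\ref{lem:match}, the $D$-tail of $\gamma_g$ has at least $J$ runs. The $R$-tail has at most $J$, which proves \eqref{eq:late}.

Let $\cB$ be the set of all lines $\Delta(g)^{-1}\ell$, where $g\in G$ and $\ell$ is the direction of a run in the $D$-tail of $\gamma_g$. If $p$ is a point of that tail, then $\Delta(g^{-1}p)$ depends only on the vertex $g^{-1}po$, which is a bounded distance from $o$. So $\cB$ is finite; let $m=|\cB|$.

Suppose that $R\ge\max(D,m)^+$ and $gB(R_0+m)\subseteq\cG_R^J$. Let $\ell$ be the direction of a run in the $D$-tail of $\gamma_g$, and put $\ell_0=\Delta(g)^{-1}\ell$. For $h\in B(m)$, Lemma~\ref{lem:match} and \eqref{eq:late} show that $\ell$ is the direction of a run in the $D$-tail of $\gamma_{gh}$. Hence $\Delta(h)^{-1}\ell_0\in\cB$. The $m+1$ sets $\Delta(B(j))\ell_0$, $0\le j\le m$, thus form an increasing chain of non-empty subsets of $\cB$, and two consecutive ones coincide. So the orbit of $\ell_0$ is finite and $\ell\subseteq W$.

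We have shown that $g\in\cT_R$. Hence $\cT_R$ is thick for all large $R$, and so for all $R\ge D$, since these sets decrease with $R$.
\end{proof}

\section{Averaging along an axis}\label{sec:average}

For $t\in G$ put
\[U_t=W+\bigcup_{j\ge1}\ker\bigl(\Delta(t)^j-I\bigr).\]
This is a $\Delta(t)$-invariant subspace of $V$. We have $U_{t^{-1}}=U_t$ and $U_{gtg^{-1}}=\Delta(g)U_t$. This section is devoted to the following statement.

\begin{prop}\label{prop:contract}
Suppose that $G$ contains a hyperbolic element. Then $T$ has an end $\eta$ with the following property. If $t\in G$ is hyperbolic and its attracting end is not $\eta$, then every complex eigenvalue of $\Delta(t)$ on $V/U_t$ has modulus less than $1$.
\end{prop}

\subsection{The end $\eta$}
By Proposition~\ref{prop:tame} we can choose elements $g_i$, for $i\ge D$, with $g_iB(i)\subseteq\cT_i$. We may also assume that $d_T(o,g_io)\to\infty$: start with a much larger ball in $\cT_i$, and if necessary multiply its centre on the right by a high power of a hyperbolic element.

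For $y\in G$ let $\gamma^y=g_i^{-1}\gamma_{g_iy}$. This path ends at $y$ and depends on $i$, which we suppress. From now on, points and positions refer to these translated paths.

By Lemma~\ref{lem:basic}(3), the number of non-flat transitions of $\gamma^1$ tends to infinity with $i$. After passing to a subsequence, we may assume that for each $m$ the initial position of the $m$-tail of $\gamma^1$ is a vertex $w_m$ independent of $i$, for large $i$. The distances $d_T(w_m,w_{m+1})$ are bounded, and by Lemma~\ref{lem:basic}(2) each vertex occurs only finitely often in the sequence $(w_m)$. So $(w_m)$ converges to an end of $T$. This is our $\eta$.

\subsection{Cutting normal forms into blocks}
Let $t$ be as in Proposition~\ref{prop:contract} and put $A=\Delta(t)$. Suppose that the conclusion fails. Then there is a non-zero linear map $\varphi:V\otimes\mathbb C\to\mathbb C$ with
\begin{equation}\label{eq:phi}
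\varphi(U_t)=0,\qquad \varphi\circ A=\zeta\varphi,\qquad|\zeta|\ge1 .
\end{equation}

Removing the interior of an oriented edge divides $T$ into two parts. We say that the part containing the initial vertex is \emph{behind} the edge, and that the other is \emph{ahead} of it. As $\eta$ is not the attracting end of $t$, we can choose an edge $e$ on the axis of $t$, oriented in the direction of translation, with $\eta$ behind $e$. Let $\Lambda\cong\Z^n$ be the stabilizer of $e$, and choose $c\in\Lambda$ with $\varphi([c])\ne0$. Below, a \emph{constant} may depend on the automatic structure and on $t,e,c$, but not on the variables $N,y,i,r$.

Put $X_m=(\Lambda t\Lambda)^m$ for $m\ge1$, and $X_0=\Lambda$. This is a finite union of cosets $y\Lambda$, and $\Delta(X_m)=\{A^m\}$. Write $y\in X_m$, $m\ge1$, as $y_1\cdots y_m$ with $y_j\in\Lambda t\Lambda$. The edges
\[e_k(y)=y_1\cdots y_ke\qquad(0\le k\le m)\]
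are coherently oriented and lie in order along a geodesic, spaced by the translation length of $t$. They are thus determined by $ye$. In particular they do not depend on the factorization, and $e_k(yc)=e_k(y)$. If $h_ke=e_k(y)$ for each $k$, then $h_k\in X_k$, $h_{k-1}^{-1}h_k\in\Lambda t\Lambda$ and $h_k^{-1}y\in X_{m-k}$.

By Lemma~\ref{lem:basic}(3), the positions of the $D$-tail of $\gamma^y$ are within a constant distance of $ye$. So we can fix a constant $m_0\ge1$ such that, for all $N\ge1$ and $y\in X_{N+m_0}$,
\begin{equation}\label{eq:m0}
\begin{array}{c}\text{the positions of the $D$-tail of $\gamma^y$ are ahead of $e_N(y)$,}\\ \text{at distance greater than $\rho(K|c|+1)$ from it.}\end{array}
\end{equation}
Fix $N\ge1$ and put $Y=X_{N+m_0}$.

The elements $f\in G$ whose position is behind $e$ and within distance $\rho$ of it form a finite union of cosets $\Lambda f$. Let $F$ be a set of representatives of these cosets. Suppose that $y\in Y$ and that $\gamma^y$ has a position behind $e$. For $0\le k\le N$, let $\tau_k(y)$ be the last time at which the position of $\gamma^y$ is behind $e_k(y)$. Then $\tau_0\le\dots\le\tau_N$, and we can write uniquely
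\[\gamma^y(\tau_k(y))=h_k(y)f_k(y),\qquad h_k(y)e=e_k(y),\quad f_k(y)\in F.\]
Let $q_k(y)$ be the state at time $\tau_k(y)$. For $k\ge1$ let $\sigma_k(y)$, the $k$-th \emph{block}, be the path in $\fA$ from time $\tau_{k-1}(y)$ to time $\tau_k(y)$. Finally, put
\begin{gather*}
a_k(y)=h_{k-1}(y)^{-1}h_k(y)\in\Lambda t\Lambda,\qquad z(y)=h_N(y)^{-1}y\in X_{m_0},\\
\delta_k(y)=h_k(y)^{-1}h_k(yc)\in\Lambda .
\end{gather*}
The elements $\delta_k(y)$ are the carries mentioned in the introduction. The definitions give
\begin{equation}\label{eq:carry}
\delta_{k-1}(y)\,a_k(yc)=a_k(y)\,\delta_k(y),\qquad z(y)\,c=\delta_N(y)\,z(yc).
\end{equation}

\begin{lemma}\label{lem:blocks}
There is a constant $C$ such that, for each $y\in Y$, the following hold for all sufficiently large $i$.
\begin{enumerate}
\item The paths $\gamma^y$ and $\gamma^{yc}$ have positions behind $e$, so all the data above are defined.
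\item The blocks of $\gamma^y$ and $\gamma^{yc}$ have length at most $C$, and $|\delta_k(y)|\le C$ for $0\le k\le N$.
\item $|\varphi(\pi(z(y)))|\le C$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Choose $m$ so that $w_m$ is behind $e$, at distance greater than $\rho K|y|$ from it. For large $i$, the first point of the $m$-tail of $\gamma^1$ has position $w_m$, so it is matched with a point of $\gamma^y$ whose position is behind $e$. From that point on, the positions of $\gamma^y$ stay in a ball independent of $i$. By Lemma~\ref{lem:basic}(3), for large $i$ the part of $\gamma^y$ from time $\tau_0(y)$ onwards lies in the $i$-tail. For large $i$ we also have $g_iy\in\cT_i$. All of this applies equally to $yc\in Y$.

(2) By the definition of $\cT_i$, any subpath of $\gamma^y$ that starts no earlier than $\tau_0(y)$ and ends before the $D$-tail begins is plain and non-redundant. Together with \eqref{eq:proper} and \eqref{eq:m0}, this gives:
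\begin{itemize}
\item[($*$)] if $s\ge\tau_0(y)$ and the position of $\gamma^y(s)$ is within $\rho(K|c|+1)$ of $e_k(y)$, where $0\le k\le N$, then $\gamma^y(s)$ precedes the $D$-tail and $|s-\tau_k(y)|$ is bounded by a constant.
\end{itemize}
In particular $\gamma^y(\tau_N(y))$ precedes the $D$-tail. So each block is plain and non-redundant. Its end positions are a bounded distance apart, and \eqref{eq:proper} bounds its length. The same holds for $yc$.

The paths $\gamma^y$ and $\gamma^{yc}$ asynchronously $K|c|$-fellow travel. Choose matched pairs $(s,\tau_k(yc))$ and $(\tau_k(y),s')$. The matching is monotone, so $s\ge\tau_k(y)$ or $s'\ge\tau_k(yc)$. Suppose the former; the other case is symmetric. The position of $\gamma^y(s)$ is within $\rho(K|c|+1)$ of $e_k(y)$, so $s-\tau_k(y)$ is bounded by ($*$). Hence the distance from $h_k(y)f_k(y)$ to $h_k(yc)f_k(yc)$ is bounded, and so is $|\delta_k(y)|$.

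(3) The part of $\gamma^y$ from time $\tau_N(y)$ to the last point before the $D$-tail is plain and non-redundant, and its end positions are a bounded distance apart. So it has bounded length. Thus $z(y)$ is the product of $f_N(y)$ and the element represented by a path with boundedly many non-flat transitions, whose runs have directions in the $\Delta(G)$-invariant subspace $W$. By \eqref{eq:cocycle}, deleting a complete flat cycle from one of these runs changes $\pi$ by a vector of $W$. Deleting all complete flat cycles leaves a path of bounded length. So $\pi(z(y))$ lies in $W$ plus a fixed finite set, and $\varphi$ vanishes on $W$.
\end{proof}

\subsection{Exchanging blocks}
We define a finite directed graph $\Gamma$, independent of $N$. Its vertices are the tuples $(q,f,\tilde q,\tilde f,\delta)$, where $q,\tilde q$ are states, $f,\tilde f\in F$, and $\delta\in\Lambda\cap B(C)$. An edge from $(q,f,\tilde q,\tilde f,\delta)$ to $(q',f',\tilde q',\tilde f',\delta')$ is a pair $(\sigma,\tilde\sigma)$ of paths in $\fA$ of length at most $C$, from $q$ to $q'$ and from $\tilde q$ to $\tilde q'$ respectively, such that:
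\begin{itemize}
\item[(E1)] the elements $a=f\,\overline\sigma\,f'^{-1}$ and $\tilde a=\tilde f\,\overline{\tilde\sigma}\,\tilde f'^{-1}$ lie in $\Lambda t\Lambda$, and $\delta\tilde a=a\delta'$;
\item[(E2)] when $\sigma$ is read in the Cayley graph starting at $f$, every point after the first has position ahead of $e$, and likewise for $\tilde\sigma$ starting at $\tilde f$.
\end{itemize}
When Lemma~\ref{lem:blocks} applies to $y$, the vertices
\[v_k(y)=\bigl(q_k(y),f_k(y),q_k(yc),f_k(yc),\delta_k(y)\bigr)\qquad(0\le k\le N)\]
and the edges $(\sigma_k(y),\sigma_k(yc))$ form a path of length $N$ in $\Gamma$. We call it the \emph{record} of $y$.

Let $Y_r=\{y\in Y:\|\pi(y)\|\le r\}$. The map $\pi$ sends each of the finitely many cosets $y\Lambda\subseteq Y$ bijectively onto a translate of a lattice in $V$. So $Y_r$ is finite, and
\begin{equation}\label{eq:folner}
|Y_{r+s}|/|Y_r|\to1\quad\text{as }r\to\infty,\text{ for each fixed }s.
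\end{equation}
For each $r$, choose $i$ so large that Lemma~\ref{lem:blocks} applies to all elements of $Y_{2r}$. Write $\Prob$ and $\Av$ for probability and average with respect to the uniform distribution on $Y_r$. The notation $o(1)$ refers to $r\to\infty$ with $N$ fixed. Since $\pi(yc)-\pi(y)=A^{N+m_0}[c]$ for all $y\in Y$, \eqref{eq:folner} gives
\begin{equation}\label{eq:invariant}
\Av\psi(yc)=\Av\psi(y)+o(1)
\end{equation}
for any functions $\psi$ on $Y_{2r}$ that are bounded independently of $r$.

\begin{lemma}\label{lem:exchange}
Let $\mathbf p$ and $\mathbf p'$ be paths of length $N$ in $\Gamma$ with the same initial vertex and the same terminal vertex. Then
\[\Prob(y\text{ has record }\mathbf p)=\Prob(y\text{ has record }\mathbf p')+o(1).\]
\end{lemma}

\begin{proof}
Let $f'_k,\tilde f'_k,\delta'_k$ be the entries of the vertices of $\mathbf p'$. Let $(\sigma'_k,\tilde\sigma'_k)$ be its edges, and let $a'_k,\tilde a'_k$ be the elements given by (E1). Suppose that $y\in Y_r$ has record $\mathbf p$. Abbreviate $h_0(y)$, $a_k(y)$ and $z(y)$ to $h_0$, $a_k$ and $z$, so that $y=h_0a_1\cdots a_Nz$. Put
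\[h'_k=h_0a'_1\cdots a'_k,\qquad y'=h'_Nz .\]
Then $y'\in Y$ and $e_k(y')=h'_ke$ for $k\le N$. Since $\Delta(h_0)=I$ and the products $a_1\cdots a_N$ and $a'_1\cdots a'_N$ both have image $A^N$ under $\Delta$, we have
\[\pi(y')-\pi(y)=\pi(a'_1\cdots a'_N)-\pi(a_1\cdots a_N).\]
The norm $s$ of this vector depends only on $\mathbf p$ and $\mathbf p'$, and $y'\in Y_{r+s}$. We take $r\ge s$.

In $\gamma^y$, replace the $N$ blocks by $\sigma'_1,\dots,\sigma'_N$. The end states agree, so the new path is accepted. Its blocks begin and end at the points $h'_kf'_k$, and it ends at $y'$. By uniqueness it is $\gamma^{y'}$. The position of $h'_kf'_k$ is behind $e_k(y')$. All later positions are ahead of $e_k(y')$. For those in the new blocks this follows from (E2). For those after the last block it follows from the definition of $\tau_N(y)$, since that part of the path is the translate by $h'_Nh_N(y)^{-1}$ of the corresponding part of $\gamma^y$. Hence the times $\tau_k(y')$ are exactly the boundaries of the new blocks.

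In the same way, replace the blocks of $\gamma^{yc}$ by $\tilde\sigma'_1,\dots,\tilde\sigma'_N$. By (E1), the boundary points of the new blocks are
\[h_0\delta'_0\tilde a'_1\cdots\tilde a'_k\tilde f'_k=h'_k\delta'_k\tilde f'_k .\]
Since $\delta'_N=\delta_N(y)$, equation \eqref{eq:carry} shows that the new path ends at $h'_N\delta'_Nz(yc)=y'c$. So it is $\gamma^{y'c}$. As before, the times $\tau_k(y'c)$ are the boundaries of the new blocks. Thus $y'$ has record $\mathbf p'$.

The map $y\mapsto y'$ is injective, since the reverse substitution recovers $y$. By \eqref{eq:folner}, the probability of $\mathbf p$ is at most that of $\mathbf p'$ plus $o(1)$. The lemma follows by symmetry.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:contract}]
We derive a contradiction from \eqref{eq:phi}. With $N$ fixed, let $r\to\infty$ along a sequence for which the distribution of the record converges. Put
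\[x_k=\lim\Av[\delta_k(y)]\in V\otimes\R\qquad(0\le k\le N).\]
Applying $\pi$ to \eqref{eq:carry} gives
\begin{align*}
[\delta_{k-1}(y)]-A[\delta_k(y)]&=\pi(a_k(y))-\pi(a_k(yc)),\\
[\delta_N(y)]-A^{m_0}[c]&=\pi(z(y))-\pi(z(yc)).
\end{align*}
By Lemma~\ref{lem:blocks}, the functions $\pi(a_k(y))$ and $\varphi(\pi(z(y)))$ are bounded. So \eqref{eq:invariant} yields
\[x_{k-1}=Ax_k,\qquad\varphi(x_N)=\zeta^{m_0}\varphi([c]).\]
Consequently $|\varphi(x_k)|\ge|\varphi([c])|$ for all $k$.

Let $\nu$ be the integer given by Lemma~\ref{lem:PF} for $\Gamma$. As $\varphi$ vanishes on $\ker(A^\nu-I)\subseteq U_t$, we can write $\varphi=\varphi'\circ(A^\nu-I)$ for a linear map $\varphi'$ independent of $N$. For $0\le k\le N-\nu$ we obtain
\begin{equation}\label{eq:lower}
0<|\varphi([c])|\le|\varphi(x_{k+\nu})|=|\varphi'(x_k-x_{k+\nu})| .
\end{equation}

By Lemma~\ref{lem:exchange}, the limiting distribution of the record satisfies the hypothesis of Lemma~\ref{lem:PF}. Moreover, $x_k$ is the expectation of a fixed function of the $k$-th vertex of the record. Hence
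\[\frac1N\sum_{k=0}^{N-\nu}\|x_k-x_{k+\nu}\|\to0\quad\text{as }N\to\infty,\]
which contradicts \eqref{eq:lower}.
\end{proof}

\begin{cor}\label{cor:span}
For every $t\in G$ we have $V=U_t$.
\end{cor}

\begin{proof}
This is clear if $t$ is elliptic. Suppose that $t$ is hyperbolic and that $V\ne U_t$. Let $\chi(t)$ be the absolute value of the determinant of $\Delta(t)$ on $V/U_t$. It is invariant under conjugation, and $\chi(t)\chi(t^{-1})=1$.

We claim that $\chi(t)\le1$. If some conjugate of $t$ has attracting end different from $\eta$, this follows from Proposition~\ref{prop:contract}. Otherwise $\eta$ is the attracting end of $t$ and is fixed by $G$. Let $S$ be the stabilizer of a vertex on the axis of $t$. Then $S$ fixes the ray from that vertex to $\eta$, so $S\leqslant tSt^{-1}$. Thus $\Delta(t)^{-1}$ maps the lattice $[S]$ into itself, and does the same to its image in $V/U_t$. So $\chi(t^{-1})$ is a positive integer, which proves the claim.

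Likewise $\chi(t^{-1})\le1$. At least one of $t$ and $t^{-1}$ has attracting end different from $\eta$, so by Proposition~\ref{prop:contract} one of these two inequalities is strict. This contradicts $\chi(t)\chi(t^{-1})=1$.
\end{proof}

\section{Characterizing automaticity of GBS groups}\label{sec:proof}

We use Schur's theorem that a finitely generated linear torsion group is finite.

\begin{proof}[Proof of Theorem~\ref{thm:main}(1)]
If $\Delta(G)$ is finite then $G$ is biautomatic by \cite[Theorem~1.1]{SV}, and biautomatic groups are automatic.

Suppose that $G$ is automatic, and choose $\cL$ satisfying \eqref{eq:length}. For a flat state $q$ there are accepted paths that go round the flat cycle at $q$ any number $k$ of times and are otherwise fixed. So \eqref{eq:length} shows that the translation number $\lim_{k\to\infty}|b_q^k|/k$ is positive. As in \cite{GS}, it follows that $b_q^j$ and $b_q^{j'}$ can be conjugate only if $|j|=|j'|$.

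Hence an element of $\Delta(G)$ that preserves one of the lines $\Delta(g)\,\Q[b_q]$ acts on it as $\pm1$. The space $W$ is spanned by a finite invariant set of such lines, so $\Delta(G)$ acts on $W$ through a finite group. By Corollary~\ref{cor:span}, every element of $\Delta(G)$ has finite order. Therefore $\Delta(G)$ is finite.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}(2)]
Suppose that $G$ is asynchronously automatic. By Corollary~\ref{cor:span}, each element of $\Delta(G)$ has a positive power that acts trivially on $V/W$ and has a spanning set of eigenvectors in $V$. By Schur's theorem, $\Delta(G)$ acts on $V/W$ through a finite group. So some finite-index subgroup $\Theta\leqslant\Delta(G)$ acts trivially on $V/W$ and preserves each of a set of lines spanning $W$.

A commutator in $\Theta$ acts trivially on $W$ and on $V/W$, so it is unipotent. It also has a diagonalizable power, so it is trivial. Thus $\Theta$ is a finitely generated abelian group. Suitable powers of its generators are diagonalizable over $\Q$ and commute. They generate a finite-index subgroup that is diagonal in some basis of $V$.

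For the converse, note that a group is asynchronously automatic if a finite-index subgroup is: one appends right coset representatives to the normal forms. A finite-index subgroup of $G$ is again a rank $n$ GBS group, with modular homomorphism the restriction of $\Delta$. So we may assume that there are $x_1,\dots,x_n\in H$ such that $\Delta(G)$ is diagonal, with positive entries, in the basis $[x_1],\dots,[x_n]$. Let $H_0=\langle x_1,\dots,x_n\rangle$.

We first recall the Bass--Serre normal form. Choose representatives for the orbits of vertices of $T$, including $o$. For each representative $v$ and each neighbour $w$ of $v$, take a letter $(v,w)$ representing an element of $G$ that sends some representative to $w$. A geodesic in $T$ starting at $o$ determines a word in these letters: if the word so far represents $u$, the current vertex is $uv$ with $v$ a representative, and the next vertex is $uw$, then the next letter is $(v,w)$. Whether a word arises from a geodesic ending in $Go$ is determined by its first letter, its last letter and its pairs of consecutive letters. So these words form a regular language, and it represents each coset $gH$ once.

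Append to these words a letter from a transversal for $H/H_0$. This gives a regular language $\mathcal R$ representing each coset $gH_0$ once. Let
\[\cL=\{u\,x_1^{k_1}\cdots x_n^{k_n}: u\in\mathcal R,\ k_1,\dots,k_n\in\Z\}.\]
This language is regular and maps bijectively onto $G$.

Let $g=ux$ and $ga=u'x'$ be in normal form, where $a$ is a generator and $x,x'\in H_0$ have exponents $k_j$ and $k'_j$. The vertices $go$ and $gao$ are a bounded distance apart. So the words $u$ and $u'$ agree except for terminal subwords of bounded length, and $b=u'^{-1}u$ lies in a fixed finite subset of $G$. Applying $\pi$ to $x'=bxa$ gives $k'_j=\lambda_jk_j+O(1)$, where the $\lambda_j>0$ are the diagonal entries of $\Delta(b)$.

If $z,z'\in H_0$ satisfy $[z']=\Delta(b)[z]+O(1)$, then $d(uz,u'z')=O(1)$. Indeed, after a bounded change we may assume that $bzb^{-1}\in H$, and then $uz=u'(bzb^{-1})b$ with $[bzb^{-1}]=\Delta(b)[z]$. Thus the two normal forms asynchronously fellow travel, by traversing $x_j^{k_j}$ and $x_j^{k'_j}$ at proportional speeds for each $j$ in turn.
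\end{proof}

For $G=G(A,L')$ we have $\Delta(G)=\langle A\rangle$, so Theorem~\ref{thm:LM} follows at once.

\section{Explicit examples}\label{sec:examples}

\begin{cor}\label{cor:orth}
Suppose that $A\in GL(n,\Q)$ has infinite order and is conjugate in $GL(n,\R)$ to an orthogonal matrix. Then every group $G(A,L')$ is \cat{} and is not asynchronously automatic.
\end{cor}

\begin{proof}
The group is \cat{} by \cite[Theorem~1.1]{LM}. The eigenvalues of $A$ have modulus $1$. If a positive power of $A$ were diagonalizable over $\Q$, its eigenvalues would be $\pm1$ and $A$ would have finite order. Now apply Theorem~\ref{thm:LM}(2).
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:cat}]
The rotation through $\arccos(3/5)$ has infinite order, since its trace $6/5$ is not an integer. So Corollary~\ref{cor:orth} applies to $G_P$. Let $T$ be the regular tree of valency $10$ and $F_5$ the free group of rank $5$. Both $G_P$ and $\Z^2\times F_5$ act geometrically on $\E^2\times T$ \cite[Section~7]{LM}, and the latter group is automatic.
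\end{proof}

\begin{ex}
The groups
\[G_{k,2}=\langle a,b,t\,\|\,[a,b]=1,\ tat^{-1}=b,\ tb^2t^{-1}=a^{-2}b^k\rangle\qquad(k\in\Z)\]
of \cite{LM} have presentations with two generators and two relators, and are \cat{} exactly when $|k|\le3$. The matrix $A$ is non-scalar, with characteristic polynomial $X^2-\frac k2X+1$. It has finite order exactly when $k\in\{0,\pm2\}$.

If its eigenvalues $\lambda^{\pm1}$ are irrational and $\lambda^j\in\Q$ for some $j>0$, then $\lambda^j=\lambda^{-j}$ by Galois conjugation, and $A$ has finite order. The eigenvalues are rational only when $k^2-16$ is a square. For $k=\pm4$ the matrix is a single Jordan block, and for $k=\pm5$ it is diagonalizable. Therefore $G_{k,2}$ is automatic if and only if $k\in\{0,\pm2\}$, and asynchronously automatic if and only if $k\in\{0,\pm2,\pm5\}$. This accounts for the outcome of the computer searches reported in \cite[Section~12]{LM}.
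\end{ex}

\begin{ex}
If $A\in GL(n,\Z)$, then the rational eigenvalues of its powers are $\pm1$. So the group $\Z^n\rtimes_A\Z$ is asynchronously automatic if and only if $A$ has finite order.
\end{ex}

\begin{ex}
Automaticity passes to subgroups of finite index \cite[Theorem~4.1.4]{Eps}. Hence the amalgamated products of virtually abelian groups in \cite[Section~11]{LM} that contain $G_P$ with index two are not automatic. One of them is a torsion-free \cat{} amalgam of two Klein bottle groups.
\end{ex}

\section{Closing remarks and open questions}\label{sec:open}

Theorem~\ref{thm:main} settles the automaticity of GBS groups, but it does not give a one-sided version of the theorems on commensurators in \cite{LM} and \cite{Val}, which concern arbitrary biautomatic groups. The tree is essential in Section~\ref{sec:average}. It provides the sets $X_m$, which are closed both under right multiplication by $\Lambda$ and under the exchange of blocks. We do not know how to obtain such sets in general.

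\begin{question}
Let $G$ be an automatic group that commensurates a subgroup $H\cong\Z^n$. Must the image of $G$ in $GL(n,\Q)$ be finite?
\end{question}

Our methods also give no information about subgroups of infinite index.

\begin{question}
Can $G(A,L')$ embed in an automatic group when $A$ has infinite order?
\end{question}

Finally, a GBS group that is both \cat{} and residually finite is biautomatic \cite{SV}. So our examples do not answer the following variant of \cite[Question~12.4]{LM}.

\begin{question}
Is every residually finite \cat{} group automatic?
\end{question}

\begin{thebibliography}{99}

\bibitem{Brady} N. Brady, The geometry of asynchronous automatic structures on groups. PhD thesis, \emph{University of California, Berkeley} (1993).

\bibitem{Bri} M.R. Bridson, Regular combings, nonpositive curvature and the quasiconvexity of abelian subgroups. \emph{J. Pure Appl. Algebra} \textbf{88} (1993), 23--35.

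\bibitem{Elder} M. Elder, Automaticity, almost convexity and falsification by fellow traveler properties of some finitely generated groups. PhD thesis, \emph{The University of Melbourne} (2000).

\bibitem{Eps} D.B.A. Epstein, J.W. Cannon, D.F. Holt, S.V.F. Levy, M.S. Paterson, W.P. Thurston, Word processing in groups. \emph{Jones and Bartlett, Boston, MA}, 1992.

\bibitem{GS} S.M. Gersten, H.B. Short, Rational subgroups of biautomatic groups. \emph{Ann. Math. (2)} \textbf{134} (1991), 125--158.

\bibitem{HV} S. Hughes, M. Valiunas, Commensurating HNN-extensions: hierarchical hyperbolicity and biautomaticity. \emph{Comment. Math. Helv.} (2024). \texttt{arXiv:2203.11996}

\bibitem{LM} I.J. Leary, A. Minasyan, Commensurating HNN extensions: nonpositive curvature and biautomaticity. \emph{Geom. Topol.} \textbf{25} (2021), 1819--1860.

\bibitem{Lot} M. Lothaire, Combinatorics on words. \emph{Addison-Wesley, Reading, MA}, 1983.

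\bibitem{McC} J. McCammond, Algorithms, Dehn functions and automatic groups. Problem list (2007).

\bibitem{NS} W.D. Neumann, M. Shapiro, Equivalent automatic structures and their boundaries. \emph{Internat. J. Algebra Comput.} \textbf{2} (1992), 443--469.

\bibitem{NR} G.A. Niblo, L. Reeves, The geometry of cube complexes and the complexity of their fundamental groups. \emph{Topology} \textbf{37} (1998), 621--633.

\bibitem{Sen} E. Seneta, Non-negative matrices and Markov chains, second edition. \emph{Springer-Verlag, New York}, 1981.

\bibitem{Sha} M. Shapiro, Deterministic and non-deterministic asynchronous automatic structures. \emph{Internat. J. Algebra Comput.} \textbf{2} (1992), 297--305.

\bibitem{SV} S. Shepherd, M. Valiunas, Higher-rank GBS groups: non-positive curvature and biautomaticity (2025). \texttt{arXiv:2502.06974}

\bibitem{Val} M. Valiunas, Commensurators of abelian subgroups of biautomatic groups. \emph{Geom. Dedicata} (2023). \texttt{arXiv:2104.13688}

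\end{thebibliography}
\end{document}
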